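# ASSOCIATIVE SUBMANIFOLDS AND THE HODGE QUESTION IN $G_2$ GEOMETRY

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

Harvey and Lawson asked when a strictly positive homology class on a compact calibrated manifold has a multiple carried by a calibrated cycle. We show that this always happens for the associative calibration $\phi$ on a compact manifold with holonomy $G_2$. In fact every smooth, closed, strictly $\phi$-positive current with rational periods is a limit of rational multiples of closed immersed associative submanifolds. Consequently every such manifold contains infinitely many closed associatives. Their union is dense, and their classes span the rational homology in dimension three.

**TABLE OF CONTENTS**

1. Introduction.
2. Almost Associative Immersions.
3. Double Necks.
4. Forces and Joints.
5. Reducing the Error.
6. Screening by a Potential.
7. Exact Solutions.
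8. The Hodge Questions.

## 1. Introduction.

A calibration selects a family of volume-minimizing submanifolds, but its definition gives no reason for a closed one to exist. On a projective manifold they are supplied by algebraic geometry. On a manifold with holonomy $G_2$ there is no comparable source. Our purpose is to show that they nevertheless exist there in abundance.

Throughout, $X$ is a compact connected 7-manifold with a parallel $G_2$-form $\phi$ and with $b_1(X)=0$. The last condition holds whenever the holonomy is all of $G_2$. We set $\psi=*\phi$ and follow the notation of [HL$_2$]. Thus $G(\phi)$ is the bundle of associative planes, $\Lambda(\phi)$ is its linear span, and $\Lambda_+(\phi)$ is the convex cone it generates. A smooth current $T(\alpha)=\int\alpha(\vec T)\,dv$ is **strictly $\phi$-positive** if $\vec T$ lies everywhere in the interior of $\Lambda_+(\phi)$ in $\Lambda(\phi)$.

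In [HL$_2$, §6] Harvey and Lawson proposed analogues of the Hodge Conjecture for calibrations. The version with positivity asks when an integral class with a strictly positive harmonic representative has a multiple containing a $\phi$-cycle. For a general calibration it need not, as Lawson's example on a flat torus shows [L]. Our main result is the following.

**Theorem 1.1.** *Let $T$ be a smooth, closed, strictly $\phi$-positive current on $X$ whose homology class is rational. Then there are closed immersed associative submanifolds $A_j$ and positive integers $N_j$ such that*
$$[A_j]=N_j[T]\ \text{ in } H_3(X,\mathbf Q)\qquad\text{and}\qquad \tfrac1{N_j}A_j\longrightarrow T .$$

**Corollary 1.2.** *$X$ contains infinitely many geometrically distinct closed connected immersed associative submanifolds. Their union is dense, and their classes span $H_3(X,\mathbf Q)$.*

**Corollary 1.3.** *Hodge Questions I and II of* [HL$_2$] *have affirmative answers for $(X,\phi)$. If $\psi$ has integral periods, so does the Hodge Question for the class of $\psi$.*

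The proof gives no useful bound on $N_j$, and we do not show that the $A_j$ are embedded. Nothing is claimed about coassociative cycles.

Closed associatives were previously known in particular $G_2$-manifolds. They occur as fixed sets of involutions [J$_1$], and near the degenerate limits of twisted connected sums [CHNP], [Be] and of Kummer constructions [DPW]. We know of no earlier existence theorem for an arbitrary metric of holonomy $G_2$.

The basic difficulty is that the associative equation has index zero and its linearization is self-adjoint [Mc]. This feature underlies the counting proposals of [DS] and [J$_3$]. It also means that gluing more pieces together never produces free parameters. We now describe how the difficulty is met.

**ALMOST ASSOCIATIVE IMMERSIONS.** In §2 we approximate $T$ by closed immersions whose tangent planes are all nearly associative. Approximation on average is in the spirit of Burago–Ivanov [BI] and De Rosa–Lei–Young [DLY]. A surgery makes it uniform. The device of taking many copies and matching their pieces, used here and later, is borrowed from Kahn–Markovic [KM].

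**NECKS AS FORCES.** A Lawlor neck [La] joining two sheets acts on them as a pair of opposite point forces. Such necks have been used to smooth special Lagrangians [J$_2$], [Le] and associatives [N]. A single neck exists only if the sheets meet. In §3 we combine two necks into a model which survives small displacements of its three sheets, much as a spring does. In §§4 and 5 we insert generations of such models, with forces chosen to cancel the error. The error tends to zero, but the number of sheets tends to infinity.

**NECKS AS A POTENTIAL.** To stop this process one needs a good inverse for the linearization $D$. In §6 we find a potential $V$ for which $D+V$ has one. The idea comes from approximate cloaking [GKLU]. In §7 a last generation of necks is inserted whose collective stiffness imitates $V$, as small obstacles produce a potential in [CM]. It also produces a nonlocal term. We control that term by an averaging lemma of the kind in [GLPS] and an eigenvalue argument of Wegner's type [W].

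*Note.* Immersed manifolds are oriented and need not be connected. We write $C^a_\varrho$ for the Hölder norm on a ball of radius comparable to $\varrho$, after the ball has been rescaled to unit size. Interior elliptic estimates and the usual bounds for Green and heat kernels are used freely.

## 2. Almost Associative Immersions.

We recall some algebra from [HL$_1$, Ch. IV]. For an oriented 3-plane $\xi$ define a normal vector $\chi(\xi)$ and an angle $\theta\in[0,\pi]$ by
$$\langle\chi(\xi),w\rangle=\psi(w\wedge\xi),\qquad \phi(\xi)=\cos\theta .$$
Then $|\chi|=\sin\theta$, and $G_2$ is transitive on the planes with a given $\theta$. Each hyperplane is a copy of $\mathbf C^3$ on which $\phi=\mathrm{Re}\,dz$. If $\chi\ne0$, then $\xi$ is Lagrangian in $\chi^\perp$, with phase $\theta$ for one choice of the complex structure.

Let $L$ be immersed with $\theta$ small, and let $u$ be a small normal field. Define $E(u)$ to be the $L^2$-gradient of the integral of $\psi$ over the chain swept out between $L$ and $\exp u$. Then $E(0)=\chi$, which we call the **error** of $L$. The graph of $u$ is associative exactly when $E(u)=0$.

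The linearization $D=E'(0)$ is symmetric and elliptic, and it is a Dirac operator where $L$ is associative. If $L$ has bounded geometry at scale $\varrho$, then $Q(u)=E(u)-\chi-Du$ satisfies
$$\|Q(u)-Q(u')\|_{C^a_\varrho}\le C\varrho^{-2}\big(\|u\|_{C^{a+1}_\varrho}+\|u'\|_{C^{a+1}_\varrho}\big)\|u-u'\|_{C^{a+1}_\varrho}\tag{2.1}$$
for fields of norm small compared with $\varrho$. On an associative plane in $\mathbf R^7$ the operator is denoted $D_0$. Its Green kernel $\Gamma_0(x)F=\pm x\times F/4\pi|x|^3$ is odd and skew.

For a 3-current $T$ and a 4-current $S$ define generalized vector fields by
$$F_T(w)=T(w\lrcorner\psi),\qquad (\partial_\psi S)(w)=F_{\partial S}(w)=S(\mathcal L_w\psi).$$

**Lemma 2.1.** *The vectors $w\wedge\xi$ with $\xi\in G(\phi)$ span $\psi^\perp$. The operator $w\mapsto\mathcal L_w\psi$ mod $\psi$ has injective symbol and no kernel. Hence $\partial_\psi$ has a pseudodifferential right inverse $\mathcal R$ of order $-1$ with values in $\psi^\perp$. Both operators commute with the Hodge Laplacian.*

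**Proof.** The span is an invariant subspace of $\psi^\perp=\Lambda_7\oplus\Lambda_{27}$. Averaging over $\xi$ shows that it contains $\Lambda_7$. It also contains simple vectors, so it is larger than $\Lambda_7$.

The condition $\mathcal L_w\psi\in\mathbf R\psi$ says that $\nabla w\in\mathfrak g_2\oplus\mathbf R$, so $w$ is conformal. The conformal Killing operator has injective symbol. On a compact Ricci-flat manifold its kernel consists of parallel fields, and these vanish since $b_1=0$. The last assertion holds because $\psi$ is parallel. ∎

Fix a finite-dimensional space of vector fields which realizes every 1-jet at every point, and let $\Phi_y$ be the time-one flow of $y$. To **average at scale $\sigma$** means to average the images under $\Phi_y$ with a smooth probability density on $|y|\le\sigma$. For small $\sigma$ this is a smoothing operator on currents and on measures on the bundle of 3-planes. The average of an immersion is approximated weakly by the union of $M$ of its images, divided by $M$.

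Write $\nu_L$ for the distribution of the tangent planes of $L$.

**Theorem 2.2.** *Let $\nu$ be a smooth positive measure on $G(\phi)$. Suppose the current $T(\alpha)=\int\alpha(\xi)\,d\nu$ is closed and has rational class. Then there are closed immersions $L_j$ with*
$$[L_j]=N_j[T],\qquad \nu_{L_j}/N_j\to\nu,\qquad \max\theta\to0 .$$

**Proof.** *Step 1.* We first ignore the last condition. Let $T_r$ be the $\nu$-superposition of geodesic 3-discs of radius $r$, each divided by its volume. Then $T_r\to T$ in mass, and $T_r$ is a flat limit of finite rational combinations of such discs. So there is such a combination $P$, with distribution close to $\nu$, and a normal current $P'$ of small mass, with $P+P'$ closed and homologous to $T$.

The deformation theorem [F, 4.2.9] replaces $P'$ by a rational Lipschitz chain plus a real simplicial chain, both of small mass. The coefficients of the latter are constrained only by rational linear equations, so they can be made rational.

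Clear denominators and glue the simplices in pairs. The result is an oriented pseudomanifold, singular only at its vertices. Replace the cone at each vertex by a handlebody, mapped with small volume. Smoothing and general position now give an immersion.

*Step 2.* Let $\Theta$ be the infimum of $\limsup\max\theta$ over all sequences with the first two properties. It is attained, by a diagonal argument. Suppose $\Theta>0$. Fix $b\ll\Theta$ and put $a=b^{3/2}$.

Choose a unit speed curve $w(s)$ in $\mathbf C-\{0\}$, equal to $s$ for $s\ge1$, whose tangent angle $\vartheta$ satisfies
$$-b\le\vartheta\le0\ \text{ on }[\tfrac12,1],\qquad -\Theta-b\le\vartheta\le-b\ \text{ for } s\le\tfrac12 .$$
We also require that the curve be radial for $s\ll0$, with $|\vartheta+\Theta|\le b$. To achieve this, turn quickly, follow a line missing $0$ for a long time, and then turn slightly.

As in [HL$_1$, III.3], the set $\{w(s)^{1/3}x:x\in S^2\}$ is an immersed Lagrangian of phase $\vartheta(s)$. It agrees with $\mathbf R^3$ for $s\geq 1$, it is a graph of slope $O(b)$ for $s\ge\frac12$, and it has a second planar end. Call it the model.

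By general position $\theta\ne\pi$ on $L_j$. Hence the complex structure $J$ on $\chi^\perp$ is smooth where $\theta\ge\Theta/2$. Measure lengths in a unit $r=r_j$ so small that $L_j$, $J$ and $\theta$ are asymptotically constant on bounded sets. Let $P$ be a maximal 10-separated subset of $\{\theta\ge\Theta-b\}$.

Choose a radial function $f_0$ supported in the ball of radius 11, with $\sum\partial_i^2f_0\le0$ for $|x|\ge\frac12$ and $\sum\partial_i^2f_0\le-1$ for $\frac12\le|x|\le10$. Let $f$ be $a$ times the sum of its copies centered on $P$, and displace $L_j$ by $J\nabla f$. The phase changes by $\sum\partial_i^2f+O(a^2)+o(1)$. It is therefore at most $\Theta-a/2$ outside the balls of radius $\frac12$ about $P$.

Now replace the unit ball about each $p\in P$ by the model, sheared by $x+iy\mapsto x+i(y+\nabla\tilde f(x))$. Here $\tilde f$ extends $f$ from that ball with $C^2$-norm $O(a)$. For $s\ge\frac12$ the phase is at most $\Theta-a+O(b^2)$. For $s\le\frac12$ it lies between $-3b$ and $\Theta-b+O(a)$. So $\theta\le\Theta-a/2$ everywhere. The price is one free end for each $p$. At a fixed large radius $R_1$ this end is $O(b)$-close to an associative plane $\zeta_p$.

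*Step 3.* Let $P'$ be a maximal $10R_1$-separated subset of $\{\theta\le b\}$. Give each point of $P$ and $P'$ the weight $r^3/N_j$. The total weight of $P$ tends to zero, while in the limit the tangent planes at $P'$ dominate a multiple of $\nu$.

Average both families of planes at a scale $\sigma\ll a$ and project them to $G(\phi)$. For large $j$ the density coming from the $\zeta_p$ is everywhere less than the density coming from $P'$. Take a large number of images $\Phi_yL_j$ and count points in small cells of $G(\phi)$. We find that each copy of a point of $P$ can be assigned its own copy of a point of $P'$, arbitrarily near to it, with tangent plane $O(b)$-close to $\zeta_p$.

Remove a disc of radius $R_1$ about the second point and attach the free end in its place. On the connecting annulus $\theta=O(b)$. The changes take place in small balls and involve a vanishing fraction of the volume. Letting $j\to\infty$ and then $\sigma\to0$ contradicts the minimality of $\Theta$. ∎

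**Definition 2.3.** Let $m$ be a measure on $G(\phi)$. Planes $\zeta_i\in G(\phi)$ are **$\epsilon$-equidistributed**, with weight $N$, if $G(\phi)$ is partitioned into sets $Y_i$ with $m(Y_i)=1/N$, each within distance $\epsilon$ of $\zeta_i$.

Set $H_\lambda=e^{-\lambda^2\Delta}$, where $\Delta$ is the Hodge Laplacian.

**Proposition 2.4.** *Let $T$ be as in Theorem 1.1 and let $\epsilon>0$ be small. There are $h<\epsilon$ and a closed immersion $L$ with $[L]=n[T]$ and with $L/n$ within flat distance $\epsilon$ of $T$. After lengths are multiplied by $1/h$, they have the following properties, where $N=nh^4$.*

(a) *The angle $\theta$, the second fundamental form, and their first ten derivatives are at most $\epsilon$.*

(b) *$L$ carries a 20-separated, 100-dense set of marked points. The associative planes $\zeta_i$ nearest to their tangent planes are $\epsilon$-equidistributed for a smooth measure $m$.*

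(c) *The volume of $L$ in any ball of radius $r\ge\epsilon$ is at most $CNr^7$.*

(d) *$F_{L/N}=\partial_\psi S$ with $|H_1S|\le\epsilon$.*

*The constant $C$, and the bounds on the density of $m$, its reciprocal and its derivatives, depend only on $T$.*

**Proof.** The exact 4-forms $\mathcal L_{\nabla f}\psi$, regarded as 3-currents, take values in $\Lambda(\phi)=\Lambda_1\oplus\Lambda_{27}$ and span it. So $T$ is the mean of finitely many homologous strictly positive currents $T_a$ which span $\Lambda(\phi)$ at each point. By a partition of unity each $T_a$ comes from a smooth positive measure on $G(\phi)$.

Apply Theorem 2.2 to each $T_a$, and average at scales tending slowly to zero. The averages $T_a'$ converge smoothly to $T_a$. We seek diffeomorphisms $\Psi_a$ near the identity with $\sum F_{\Psi_{a*}T_a'}=0$. At $T_a$ the adjoint of the linearized equation sends $w$ to the contractions of $\mathcal L_w\psi$ with the $\vec T_a$. By Lemma 2.1 it has injective symbol and no kernel. The implicit function theorem therefore gives solutions $\Psi_a$ tending smoothly to the identity.

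Fix a late term of the sequence. Choose $h$ small enough for (a), and choose marked points which are asymptotically uniformly distributed as $h\to0$. Let $m$ be the averaged distribution of their planes, divided by $N$. Finally replace each average by a large finite sample.

Then (c) and (d) follow from weak convergence, with $S=\mathcal RF_{L/N}$. So does (b), because weak convergence to a positive density on a compact connected manifold can be realized by moving mass a uniformly small distance. ∎

## 3. Double Necks.

Two associative planes $\xi_0,\xi_1\subset\mathbf R^7$ meeting only at $0$ span a hyperplane, in which both are special Lagrangian. They are the asymptotic planes of a family of Lawlor necks, diffeomorphic to $S^2\times\mathbf R$ and related by dilation ([La], [J$_2$]). The ends are graphs of
$$\pm a\,\Gamma_0(x)n+O(|x|^{-4}),\qquad a>0 .$$
Here $n=n(\xi_0,\xi_1)$ is a unit normal to the hyperplane, chosen so that the plus sign belongs to $\xi_0$.

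Fix a smooth, symmetric, $G_2$-invariant transition probability on the associative Grassmannian. Take it to be supported on transverse pairs with distinct characteristic angles.

**Lemma 3.1.** *Let $w(\xi)\perp\xi$ be continuous, and suppose $\langle n,w(\xi_0)-w(\xi_1)\rangle=0$ on the support of this probability. Then $w(\xi)$ is the normal component of a fixed vector.*

**Proof.** For fixed $n$ the planes normal to $n$ form $SU(3)/SO(3)$. Any two of them are joined by a chain of pairs from a given open invariant set. So $\langle n,w(\xi)\rangle$ depends only on $n$. This function of $n$ is linear on each coassociative plane. Any two vectors lie in such a plane, so it is linear. ∎

Now take two pairs $(\xi_0,\xi_1)$ and $(\xi_0,\xi_2)$ near this support, with normals $n_1,n_2$. Take also $a_1,a_2\in[1,2]$ and $e\in\xi_0$ with $1\le|e|\le2$. For vectors $v_i\perp\xi_i$ put
$$\mu=\langle n_2,\Gamma_0(e)n_1\rangle,\qquad l_i=\langle n_i,v_0-v_i\rangle\quad(i=1,2).$$

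**Proposition 3.2.** *For large $R$ and $|\mu|\ge R^{-1/2}$ there is a complete immersed associative $\Sigma\subset\mathbf R^7$ with three ends, asymptotic to affine planes $P_i$ parallel to $\xi_i$, with the following properties.*

(1) *The ends are graphs of $\Gamma_0(x)F_i+O(|x|^{-3})$. The **forces** $F_i$ sum to zero, and $F_i=-a_in_i+O(R^{-3})$ for $i=1,2$.*

(2) *$\Sigma$ depends smoothly and $G_2$-equivariantly on the parameters. Replacing $e$ by $-e$ replaces $\Sigma$ by $-\Sigma$ and preserves the forces. The parameters, together with a translation, are local coordinates for triples of affine associative planes.*

(3) *For each $v=(v_0,v_1,v_2)$ there is a solution of $DJ_v=0$ equal to $v_i+\Gamma_0(x)(qv)_i+O(|x|^{-3})$ on the ends. The **stiffness** $q$ is symmetric, and*
$$\langle qv,v\rangle=-\frac{2R^2}{\mu}\Big(l_1l_2+O(R^{-1/2})|v|^2\Big).\tag{3.1}$$

(4) *For $0<\gamma<2$, $D$ is an isomorphism from fields of order $|x|^{-\gamma}$ to fields of order $|x|^{-\gamma-1}$. This holds for scaled local Hölder norms and for scaled local $L^4$-Sobolev norms.*

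*The remainders in $|x|$, the norm of the inverse in* (4)*, and the derivatives of the coordinates in* (2) *are bounded by powers of $R$.*

**Proof.** On a Lawlor neck a normal field is a pair $(f,\alpha)$ consisting of a function and a 1-form. The equation $Du=0$ reads $d^*\alpha=0$, $*d\alpha=\mp df$. If $u$ decays, then $f$ is harmonic and so vanishes, and $\alpha$ is the differential of a bounded harmonic function. Thus the decaying kernel is spanned by the dilation field $j$.

By [LM], $D$ has index zero for the weights in (4), and its cokernel is also spanned by $j$. Let $\tilde n$ equal $n$ far out on the second end and vanish elsewhere, apart from a cutoff region. Green's formula gives $\int\langle D\tilde n,j\rangle\ne0$.

Set $P_0=\xi_0$, $P_1=\xi_1+b_1n_1$ and $P_2=\xi_2+Re+b_2n_2$. Place Lawlor necks with parameters $a_1,a_2$ near $0$ and $Re$, and add their tails over $P_0$. The tail of each neck has a value of size $R^{-2}$ at the other neck. Center that other neck on $P_0$ translated by this value. It is then also centered on $P_i$, provided $(b_1,b_2)=R^{-2}\mu\,(a_2,a_1)$.

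Let $\rho$ be one plus the distance to the nearer neck. After patching, the error is $O(R^{-3}\rho^{-2})$, and so are its derivatives in the parameters.

Consider $(u,\beta_1,\beta_2)\mapsto D(u+\beta_1\tilde n_1+\beta_2\tilde n_2)$ with weight $\rho^{-\gamma}$. Impose on $u$ one local orthogonality condition to $j$ on each neck. This operator has index zero, and its inverse is bounded uniformly in $R$. Otherwise, rescaling where the weighted norm is attained would give a nonzero solution of the homogeneous problem on a Lawlor neck, or on a plane with one or two punctures. The first is excluded by the preceding paragraphs. In the second the singularities are removable because $\gamma<2$, and the solution vanishes because $\gamma>0$.

The contraction principle now gives $\Sigma$, with
$$(b_1,b_2)=R^{-2}\mu\,(a_2,a_1)+O(R^{-3}),\tag{3.2}$$
and the same remainder bound holds for derivatives. Expanding on the ends gives (1). The forces sum to zero by Stokes' theorem applied to $w\lrcorner\psi$ with $w$ constant. All choices can be made equivariantly.

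Since $|\mu|\ge R^{-1/2}$, (3.2) can be inverted, which proves (2). Translating the planes gives $J_v$, and $q$ is symmetric by Green's formula. Under this translation $\dot b_i=-l_i$, and $\sum\langle\dot F_i,v_i\rangle$ equals $\dot a_1l_1+\dot a_2l_2$ to leading order. This gives (3.1).

Finally, drop the two orthogonality conditions. The operator above is then onto, with kernel spanned by the variations of $a_1,a_2$. By (3.2) a unique combination of these cancels $\beta_1,\beta_2$. This proves (4). ∎

Suppose $L$ is a graph over $t\Sigma$ for $\rho\le2r$, where now $\rho=t+|x|$. Suppose its scale-invariant $C^2$-norm is at most $R^{-C}$. Applying (4) to a cutoff of $u$ gives
$$\sup_{\rho\le r}\rho^\gamma|u|\le R^C\Big(\sup_{\rho\le2r}\rho^{\gamma+1}|Du|+\sup_{r\le\rho\le2r}\rho^\gamma|u|\Big).\tag{3.3}$$

We need one more invariant. Cut off the tails of $\Sigma$ at a large radius and integrate $\psi$ over a compact chain joining $\sum P_i$ to the result. The limit of this integral is the **action** $\mathsf c(\Sigma)$. It is odd under $\Sigma\mapsto-\Sigma$. The error on the $i$th cutoff annulus has integral $-F_i$, so translating $P_i$ by $v$ changes $\mathsf c$ at the rate $-\langle F_i,v\rangle$. In particular $\mathsf c$ vanishes on no open set.

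Given $\xi_0$, let $\varpi^0$ be the following probability measure on the parameters. The planes $\xi_1,\xi_2$ are drawn independently from the transition probability. The variables $a_1,a_2,e$ have fixed smooth densities, that of $e$ being radial. We draw double necks from the measure
$$\varpi=|\mu|\,\beta(R^{1/2}\mu)\,\varpi^0 ,$$
where $\beta$ is an even cutoff which vanishes on $[-2,2]$ and equals 1 outside $[-3,3]$.

## 4. Forces and Joints.

From here through §7, lengths on $X$ are multiplied by $1/h$ and $m$ is as in Proposition 2.4. The size of the necks is a small number $t$, and $\lambda=t^{1/2}$.

We write $A\lesssim A'$ for $A\le(\log\frac1t)^CA'$, and $O(\cdot)$ allows the same factor. Until §7 the constant $C$ is independent of $h$ and $N$. We always assume $R\lesssim1$.

The kernel bounds for $\mathcal R$ are scale invariant. As operators on bounded fields,
$$\|\mathcal R(1-H_s)\|\le Cs\quad(s\le2),\qquad \|\nabla^a\mathcal R(H_\lambda-H_2)\|\lesssim\lambda^{1-a}\quad(a\ge1).\tag{4.1}$$

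For each $\zeta\in G(\phi)$ the implicit function theorem gives an associative disc $U_\zeta$ of radius 3. It depends smoothly on $\zeta$ and is $O(h)$-close to the geodesic disc. Let $Z$ be the space of pairs $z=(\zeta,x)$ with $x\in U_\zeta$, with the measure $dz=dm\,dv$.

A **load** is a bounded normal field $g$ on $Z$. No continuity in $\zeta$ is assumed. Its **resultant** is the vector field $\pi_*g$ obtained by pushing $g\,dz$ forward to $X$. A load is **negligible** if it equals $Du+r$, where $u$ has compact support in each disc and $|u|+|r|\lesssim\lambda$. The first variation of $F$ gives
$$\pi_*Du=\partial_\psi\,\pi_*(u\wedge\xi).\tag{4.2}$$

Fix in each disc a **working region**, which is a ball or spherical shell of width $\gtrsim1$. Choose $b\ge0$ supported there, with derivatives $\lesssim1$, so that $z\mapsto T_xU_\zeta$ carries $b\,dz$ to the riemannian measure on $G(\phi)$. A **random disc through** a plane is one drawn from the corresponding conditional measure.

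By Lemma 2.1, each field $S\perp\psi$ equals $\pi_*(u_S\wedge\xi)$, where $u_S$ is $b$ times a pointwise linear function of $S$. Thus $\pi_*Du_S=\partial_\psi S$.

**Definition 4.1.** Start with $z=(\zeta,x)$ and a double neck $\Sigma\subset T_xX$ with $\xi_0=T_xU_\zeta$. Choose points $o_i\in P_i$ near the necks, with smooth densities, and translate $o_0$ to the origin. For $i=1,2$ transport $\xi_i$ to $\exp(to_i)$ and take a random disc through it.

The resulting configuration is a **joint**. Its three points are its **feet**, and $x$ is the principal foot. An **intensity** is a function $I(z,\Sigma)$, and it defines the measure $I\,d\varpi\,dz$ on joints. Its **mean force** $f_I$ is the load obtained by placing $F_i$ at the $i$th foot and integrating.

We call $I$ even or odd according to its behavior under $\Sigma\mapsto-\Sigma$. By invariance, the intensity $b$ has mean force $O(t)$.

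**Lemma 4.2. (The Balancing Lemma).** *Let $g$ be a load in the working region with $|g|\lesssim1$, and suppose*
$$\pi_*g=\partial_\psi S+r,\qquad |S|+|r|\lesssim\lambda .\tag{4.3}$$
*Then there is an even intensity $I\ge0$, supported within $O(\lambda)$ of that region, such that $g-f_I$ is negligible. The function $I$ and its derivatives in $\Sigma$ are $\lesssim1$. The bound for $I$ itself depends on those for $g$, $S$ and $b$, but not on $R$.*

**Proof.** We may use signed intensities, since a multiple of $b$ can be added at the end. We work modulo their mean forces and modulo negligible loads.

By invariance $\int F_0\otimes F_0\,d\varpi$ is a positive scalar $c$. The intensity $c^{-1}\langle F_0,g\rangle$ has mean force $g-\mathcal Tg$, where $\mathcal Tg$ is carried by the other two feet. Let $\mathcal T^0$ be the same operator with $t=0$. It preserves resultants.

Let $\mathcal S$ be smoothing along each disc, with kernel supported at distances between $\lambda$ and $2\lambda$. Applying a local Green operator shows that $g-\mathcal Sg$ is negligible.

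So $g$ is equivalent to $\mathcal T\mathcal S\mathcal Tg$. This operator passes to a random disc, slides a distance about $\lambda$, and passes to another random disc. The map sending an associative plane and a nonzero vector in it to that vector is a submersion. Hence the kernel is smooth in its output variables, at scale $\lambda$ in $x$. Setting $t=0$ changes it by a relative amount $O(t/\lambda)=O(\lambda)$.

Thus $g$ is equivalent to $g_1=\mathcal T^0\mathcal S\mathcal T^0g$, which is smooth at scale $\lambda$. Its first derivative bounds are uniform in $R$, because the density of $\varpi$ is uniformly Lipschitz. By (4.2), $g_1$ satisfies (4.3) with some $S_1$.

In both uses of this lemma $S\perp\psi$, and we include this among the hypotheses. Then $S_1\perp\psi$ as well. Put
$$S_2=H_\lambda S_1+\mathcal R(1-H_\lambda)\pi_*g_1,\qquad g_2=\mathcal T^0(g_1-Du_{S_2}).$$
By (4.1), $S_2$ is $O(\lambda)$ and smooth at scale $\lambda$. So $g_2$ is equivalent to $g$ and has resultant $O(\lambda)$. It has the form $b\,f(x,\xi)$, with $f$ smooth in $\xi$ and smooth at scale $\lambda$ in $x$.

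For a normal field $w$ on the Grassmannian, consider the intensity $b\sum_i\langle F_i,w(\xi_i)\rangle$. At $t=0$ its mean force is $b\,\mathcal Fw$. Here $\mathcal F$ is symmetric, nonnegative, and equal to a positive scalar plus a smoothing operator. It converges in norm as $R\to\infty$.

By Lemma 3.1 the kernel of the limit consists of the normal components of constant vectors. These lie in the kernel for every $R$, since $\sum F_i=0$. So $\mathcal F$ is uniformly invertible on fields of mean zero. Solve $\mathcal Fw=f+O(\lambda)$ at each $x$. Restoring $t$ costs a further $O(t/\lambda)$. ∎

We now pass to an actual immersion $L$. Suppose that the planes $\zeta_i$ are $t^{3/2}$-equidistributed, and that near the working region $L$ contains graphs over the $U_{\zeta_i}$ with all $C^a_\lambda$-norms $\lesssim t^2$. For $\zeta\in Y_i$, identify $U_\zeta$ with the $i$th graph by nearest-point projection. In this way every joint has its feet on $L$. A load $g$ gives a field $\bar g$ on $L$ by averaging over $Y_i$.

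**Lemma 4.3. (The Sampling Lemma).** *Let $0\le I\lesssim1$, $t^{-1/2}\le K\le t^{-2}$ and $\ell=K^{-2/5}$. There is a set of joints whose feet are $10\ell$-separated on $L$, with the following property. Every dyadic coordinate cube $O\subset L$ of side $s\in[\ell,1]$ contains $\lesssim1+Ks^3$ feet, and*
$$\Big|\sum_{\text{feet in }O}F-K\int_O\bar f_I\Big|\lesssim K^{4/5}s^2.\tag{4.4}$$
*The same holds for the actions, placed at the principal feet.*

**Proof.** Take a Poisson process of joints with $KN$ times the measure of Definition 4.1. Delete each joint having a foot within $10\ell$ of another foot. By Chernoff's inequality each estimate below fails with probability at most $\exp(-\log^2\frac1t)$.

Before deletion the count in $O$ is as stated, and the difference in (4.4) is $\lesssim1+(Ks^3)^{1/2}$. We claim that $\lesssim1+Ks^3\cdot K\ell^3$ of these joints are deleted.

Suppose two joints which both have feet near $O$ collide. Then those feet are within $12\ell$ of each other. A cube of side $50\ell$ contains two feet with probability $\lesssim(K\ell^3)^2$, independently for disjoint cubes, and it contains $\lesssim1$ feet in all. This bounds collisions of the first kind.

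Now condition on the joints with feet near $O$. The number of other joints colliding with them is Poisson, with mean $\lesssim(1+Ks^3)K\ell^3$, and each collides with $\lesssim1$ of them. This proves the claim, and (4.4) follows.

If $\mathrm{vol}\,L\le t^{-C}$, a union bound completes the proof. In general we first make the measure finitely supported. Multiply it by $t^{10}$ times less, that is, by $t^{-10}$, and record for each cube of side about $t$ the number of feet, their total force and their total action. Each joint enters boundedly many of these sums, with bounded coefficients. By the Beck–Fiala rounding theorem [BF], some finite multiset of joints has the same sums up to a bounded error.

Give each member of this multiset a Poisson multiplicity of mean $t^{10}$. The estimates above are unchanged. The bad event for one disc now shares variables with at most $t^{-C}$ others, so the Lovász Local Lemma [EL] applies. ∎

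To **insert** a joint, use normal coordinates at its principal foot. For $\rho\ge t$ its three sheets are within $O(\rho^2)$ of affine associative planes. By Proposition 3.2(2), these are the planes of a translate of $t\Sigma'$, with parameters within $O(\lambda)$ of those of $\Sigma$.

Replace the sheets by the graphs over them of the tails of $t\Sigma'$, cut off between $\ell$ and $2\ell$. Patch these to the compact part of $t\Sigma'$. The new error is
$$\chi+O(t^3\rho^{-2})\,1_{\rho\le2\ell}+\sum g_e .\tag{4.5}$$
Here $\chi$ is the old error, and there is one term $g_e$ for each foot. It is supported in $\ell\le\rho\le2\ell$, and
$$|g_e|\lesssim t^3\ell^{-3},\qquad \int g_e=-t^3\big(F+O(\lambda+\ell)\big).$$
The corresponding bounds hold for derivatives.

Call a kernel $\Gamma(x,y)$ **tame** if two conditions hold. At distances $r\le1$ it satisfies $|\Gamma|+r|\nabla_y\Gamma|\le Cr^{-2}$. Over a unit-scale cover of the remaining $y$, the suprema of $|\Gamma|+|\nabla_y\Gamma|$ have sum at most $C$.

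For a tame kernel, and for a negligible load $g$ with $|g|\lesssim1$, we have
$$\Big|\Gamma\Big(\sum g_e+Kt^3\bar f_I\Big)\Big|\lesssim K^{4/5}t^3,\qquad |\Gamma\bar g|\lesssim\lambda .\tag{4.6}$$
For the first bound, expand $\Gamma(x,\cdot)$ in successive dyadic averages down to scale $\ell$ and use (4.4). For the second, integrate by parts outside a ball of radius $t$.

## 5. Reducing the Error.

In this section $R$ is a fixed large constant. We write $B_r$ for the union of the balls of radius $r$ about the marked points.

**Definition 5.1.** A closed immersion $L$ is **$\kappa$-admissible** if it arises as follows. Start from a closed immersion $\hat L$, marked as in Proposition 2.4, on which $\theta$, the second fundamental form and its derivative are at most $\kappa$. Insert joints of sizes $t_e\le\kappa$ with feet in $B_2-B_1$. With $\ell_e=t_e^{1/5}$ we require:

1) The balls of radius $2\ell_e$ about the feet are disjoint.

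2) In these balls $L$ is a graph over $t_e\Sigma_e$ with scale-invariant $C^2$-norm at most $\kappa$.

3) $L=\hat L$ outside the balls of radius $t_e^{1/2}$.

Let $\rho$ be the minimum of 1 and the functions $t_e+\mathrm{dist}(\cdot,\text{foot})$. Within distance $\ell_e$ of a foot put
$$W=1+\ell_e^2/\rho,\qquad W'=(\ell_e/\rho)^2 ,$$
and put $W=W'=1$ elsewhere. Write $\|u\|_W=\sup|u|/W$.

**Lemma 5.2.** *Let $V$ be a complex potential vanishing on $B_3-B_{1/2}$. Suppose $\hat D+V$ is invertible on $\hat L$, and that its Green kernel $\hat\Gamma$ is tame on $B_3\times B_3$ with constant $C_0$. If $\kappa$ is small, depending only on $C_0$, then $D+V$ is invertible on $L$. Moreover, if $(D+V)u=g_1+g_2$ and $g_2$ vanishes within $2\ell_e^2$ of the feet, then*
$$\|u\|_W\le C\big(\|g_1\|_{W'}+\sup|\hat\Gamma g_2|\big).$$
*Here $C$ depends on $C_0$ and on the norm of $\hat\Gamma$ on $L^\infty$.*

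**Proof.** Let $M=\sup_{B_3}|u|/W$, and let $M'$ be the quantity in parentheses. Cut $u$ off at radius $s_e=t_e^{1/2}$ about each foot, and regard it as a field on $\hat L$. Each cutoff contributes a source of integral at most $CM\ell_e^2s_e$.

The integral of $W'$ over a ball of radius $\ell_e$ is at most $C\ell_e^3$, and these balls are disjoint. So the potential of $g_1$ is at most $CM'W$. Likewise, at points of $B_3$ with $\rho\ge\ell_e^2$, the cutoff sources contribute at most
$$CM\big(\ell_e^2s_e\rho^{-2}+\max s_e/\ell_e\big)\le C\kappa^{1/10}MW .$$
Inequality (3.3), with $\gamma=1$ and $r=\ell_e^2$, carries these bounds to the remaining points. Thus $M\le CM'+C\kappa^{1/10}M$, where the second constant depends only on $C_0$.

The same representation then bounds $u$ outside $B_3$. Invertibility follows because the index is zero. ∎

**Lemma 5.3.** *Let $L$ be $\kappa$-admissible with $\kappa$ small and all $t_e\ge t$, and with bounded geometry at scale $\varrho=\min(\rho,t^{1/2})$. Suppose $\chi=g_1+g_2$ as in Lemma 5.2, where*
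$$\|g_1\|_{W'}\le\delta,\qquad \|\varrho\chi\|_{C^3_\varrho}\le\delta W,$$
*and $|\Gamma g_2|\le C\delta$ for kernels that are tame with a fixed constant. If $\delta\ll t^2$, there is a field $u$ with $\|u\|_{C^{7/2}_\varrho}\le C\delta W$ whose graph is associative outside $B_{1/2}$ and has error at most $C\delta$.*

**Proof.** Take $V=i\beta$, where $\beta\geq0$ is supported in $B_{1/2}$ and equals 1 on $B_{1/4}$. On $\hat L$ the Weitzenböck formula gives $\|\nabla u\|_2^2\le C\|\hat Du\|_2^2+C\kappa\|u\|_2^2$. Poincaré's inequality then gives
$$\|u\|_2\le C\|\hat Du\|_2+C\|\beta u\|_2 .$$
Also $\int\beta|u|^2\le\|u\|_2\|(\hat D+i\beta)u\|_2$. So $\hat D+i\beta$ has a uniformly bounded inverse on $L^2$.

Conjugation by a small exponential weight shows that its kernel decays at a fixed exponential rate. For small $\kappa$ this beats the volume growth, so the kernel is tame.

Put $P=\mathrm{Re}\,(D+i\beta)^{-1}$. Then $DPg=g$ outside $B_{1/2}$. By Lemma 5.2, (2.1) and the inequality $W^2\varrho^{-2}\le Ct^{-2}W'$, the map $u\mapsto-P(\chi+Q(u))$ is a contraction. ∎

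**Theorem 5.4.** *Fix $\kappa>0$. Let $\epsilon_0$ be small and $\epsilon_{k+1}=\epsilon_k^{1.02}$. Start from Proposition 2.4 with $\epsilon=\epsilon_0^2$. There are $\kappa$-admissible immersions $L_k$ with weights $N_k$, each obtained from copies of its predecessor, such that:*

(1) *$L_k$ is associative outside $B_{1/2}$, its error is at most $\epsilon_k$, and its joints have size at least $\epsilon_k^{2/5}$.*

(2) *$B_{1+2^{-k}}$ contains no joints. There $L_k$ is within $\epsilon_k$ of discs $U_{\zeta_i}$, and the $\zeta_i$ are $\epsilon_k$-equidistributed.*

(3) *Let $j\le k$ and $p\in L_j-B_{5/2}$. The copies of $p$ in $L_k$, with their tangent planes, are within $C\epsilon_j$ of the original. The fraction of them in any ball of radius $\epsilon_k$ is at most $C^{k-j}(\epsilon_k/\epsilon_j)^7$.*

(4) *$F_{L_k/N_k}=\partial_\psi S$, where $|H_1S|\le\epsilon_k$ and $|H_1\psi(S)|\le\epsilon_k^{7/5}$.*

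(5) *$N_k\le\epsilon_k^{-C}$ for large $k$.*

**Proof.** Lemma 5.3, applied with no joints, gives $L_0$. Suppose $L_k$ is given, and put
$$\epsilon=\epsilon_k=t^{5/2},\qquad K=t^{-1/2},\qquad \ell=t^{1/5}.$$
Then $Kt^3=\epsilon$, $Kt^4=\epsilon^{7/5}$, $K^{-1/5}=\epsilon^{1/25}$ and $2^k\lesssim1$.

Each modification below adds to $S$ the chain it sweeps out, divided by the weight. For a displacement $u$ of size $O(\epsilon W)$ at scale $\varrho$, the density of $\psi$ on that chain is at most $|u|$ times the error. Its contribution to $H_1\psi(S)$ is therefore $\lesssim\epsilon^2/t=\epsilon^{8/5}$.

*Step 1: Copies.* For $|y|\le\epsilon$ the map $\Phi_{hy}$ moves points by at most $C\epsilon$ and changes $\psi$ by at most $Ch|y|$. The contraction of Lemma 5.3 makes $\Phi_{hy}L_k$ associative again outside $B_{1/2}$. Outside $B_{5/2}$ the correction is $Ch$-Lipschitz in $y$. So the position of a given point is a small Lipschitz perturbation of a surjective linear function of $y$.

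Take the union over a grid of $M$ values of $y$, and multiply the weight by $M$. We can take $M\le C_h\epsilon^{-C}$ with the grid finer than $\epsilon_{k+1}$. Later steps move the complement of $B_{5/2}$ by less than $\epsilon_{k+1}$. This gives (3) and (5).

*Step 2: New discs.* Partition $G(\phi)$ into $M$ times as many sets of equal measure, of diameter at most $\epsilon_{k+1}$ [GL]. Hall's theorem matches the copies of the old sets with new sets which they meet. This assigns a new plane $\zeta_i$ to each marked ball, within $C\epsilon$ of the old one.

Take as working region the middle third of the shell $B_{1+2^{-k}}-B_{1+2^{-k-1}}$. Interpolate there to $U_{\zeta_i}$, and use $U_{\zeta_i}$ inside. The error $\chi$ is now supported in the working region and is $\lesssim\epsilon$ with all derivatives. Property (4) holds up to a constant factor.

*Step 3: The resultant.* Let $F=\partial_\psi S$ be the present field. Let $S_0$ be the component of $H_2S$ in $\psi^\perp$, and put $f=\psi(H_2S)$. Without changing $\partial_\psi S$ we may replace $S$ by $H_2S+S_1+S_2$, where
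$$S_1=\mathcal R(H_\lambda-H_2)F,\qquad S_2=\mathcal R(1-H_\lambda)F .$$
By equidistribution $|H_{\lambda/2}F|\lesssim\epsilon$. So (4.1) shows that $S_0+S_1$ is $\lesssim\epsilon$ in $C^1$, and that $|H_1S_2|\lesssim\epsilon\lambda$.

Displace the discs by $-u_{S_0+S_1}$. Afterwards $|H_1S|\lesssim\epsilon\lambda$. The new error is $\epsilon\bar g+O(\epsilon\lambda)$, where
$$\epsilon g=\chi-Du_{S_0+S_1}$$
and $\chi$ has been transported to $Z$. We have $|g|\lesssim1$ and $\epsilon\,\pi_*g=(1-H_\lambda)\pi_*\chi+O(\epsilon\lambda)$. By (4.1) this is (4.3), with a field orthogonal to $\psi$.

*Step 4: Joints.* Apply the Balancing Lemma to $g$. Displacements cannot remove $f$, so we add to the intensity the odd term
$$-\,b\,\frac{f}{Kt^4}\,\frac{\mathsf c}{\int\mathsf c^2\,d\varpi},$$
together with a multiple of $b$ to preserve positivity. By invariance these have mean force $O(t)$. Insert the joints given by the Sampling Lemma.

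Let $g_1$ consist of the middle term of (4.5) and the part of the old error within $2\ell^2$ of the feet. By (4.6), Lemma 5.3 applies with $\delta\lesssim\epsilon^{1.04}$. Let $L_{k+1}$ be the resulting graph. This gives (1) and (2).

The changes in the norms of Definition 5.1 are $\lesssim t^{1/5}$, and their sum over $k$ is small. So $\kappa$-admissibility is preserved.

*Step 5: Property* (4). Inserting a joint sweeps out volume $\lesssim t^3\ell$. Hence $|H_1S|\lesssim\epsilon^{1.04}$.

The integral of $\psi$ over the chain of one joint is $t^4\mathsf c+O(t^{9/2})$. Indeed, the part beyond radius $\Lambda t$ contributes $O(t^4\Lambda^{-2})$. The part inside differs from its euclidean model by $O(t^5\Lambda^2)$, and we take $\Lambda=t^{-1/4}$.

The even part of the intensity has mean action zero, and the odd part was chosen to cancel $f$. By (4.4) for the actions,
$$|H_1\psi(S)|\lesssim\epsilon^{7/5+1/25}\ll\epsilon_{k+1}^{7/5}.\qquad∎$$

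## 6. Screening by a Potential.

The joints are a small perturbation on each marked ball. However, the Green kernel of $\hat D$ couples the balls to one another at long range. We now remove this coupling.

**Proposition 6.1.** *Let $M$ be a closed component of $\hat L$, associative outside $B_3$, with $\kappa$ small. There is a smooth real symmetric potential $V$, supported outside $B_4$, such that $\hat D+V$ is invertible and its Green kernel is tame on $B_3\times B_3$ with an absolute constant.*

**Proof.** Choose a unit normal field which is nearly constant on the marked balls. Outside $B_3$ it identifies normal fields with pairs $(f,\alpha)$. Up to sign and a symmetric potential, $\hat D$ becomes
$$\mathcal D_{\mathcal C}(f,\alpha)=\big(-d(\mathcal C\alpha),\ d\alpha+\mathcal C\,df\big),$$
where $\mathcal C:\Lambda^1\to\Lambda^2$ is the Hodge star. Formula makes sense for any positive symmetric $\mathcal C$. The substitution $f\mapsto\sigma f$ turns $\mathcal D_*$ into $\mathcal D_{\sigma*}$, modulo a symmetric potential. So every isotropic tensor $\sigma*$ can be obtained by adding a potential.

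We first solve the problem with an arbitrary $\mathcal C$. Choose a metric on $M$ which is flat near the marked points. Its operator $\mathcal D_*$ becomes invertible after adding a small constant. It stays invertible when this constant is cut off very near the marked points. Let $c$ be the resulting function.

Enlarge this metric by a factor $\Lambda^2$. Pull it back by a diffeomorphism taking $B_5$ to the euclidean balls of radius 5. Between two points of $B_5$ the Green kernel is now $\Gamma_0+O(\Lambda^{-2})$ if they lie in the same ball, and $O(\Lambda^{-2})$ otherwise.

So for large $\Lambda$, the norms of the blocks $L^2\to H^1$ between the balls have row sums bounded by an absolute constant. A Neumann series preserves this property under small perturbations of the operator inside $B_5$. We use such a perturbation to make the operator equal $\hat D$ on $B_4$. We arrange that $\mathcal C=*$ on $B_{9/2}-B_3$, and that outside $B_{9/2}$ the only potential is $(f,\alpha)\mapsto c\,(f\,dv,\mathcal C\alpha)$.

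By the theorem of Marino and Spagnolo [MS], applied on small coordinate cubes, $\mathcal C$ is the $H$-limit of tensors $\mathcal C_n=\sigma_n*$. The $\sigma_n$ are bounded above and below, and we may take them smooth and equal to 1 on $B_{9/2}$.

We use the following property of $H$-convergence [MT]. Suppose $\alpha_n\rightharpoonup\alpha$ in $L^2$, with $d\alpha_n$ and $d(\mathcal C_n\alpha_n)$ precompact in $H^{-1}$. Then $\mathcal C_n\alpha_n\rightharpoonup\mathcal C\alpha$, and $\alpha_n\wedge\mathcal C_n\alpha_n\to\alpha\wedge\mathcal C\alpha$ as distributions.

Replace $\mathcal C$ by $\mathcal C_n$ in the operator, including its potential. Suppose $(f_n,\alpha_n)$ and their images are bounded in $L^2$. Applying $d$ to the second equation bounds $f_n$ in $H^1$. Hence $d\alpha_n$ and $d(\mathcal C_n\alpha_n)$ are bounded in $L^2$.

If the images converge, the property above applies to $\alpha_n$ and then to $df_n$. So weak limits solve the limiting equation, and a sequence with weak limit zero tends to zero in norm. It follows that the operators are invertible for large $n$, and that their blocks on $B_4$ converge.

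Each of these operators is equivalent to $\hat D+V$ for a potential $V$. Interior estimates on $B_4$ turn the bounds on the blocks into tameness. ∎

Let $L$ be obtained from $L_k$ by interpolating to the discs $U_{\zeta_i}$, as in Step 2 of Theorem 5.4. It equals these discs on $B_1$, and its error is $\lesssim\epsilon_k$.

**Corollary 6.2.** *Fix a small $\kappa$. There are real symmetric potentials $V$ on $L$, supported outside $B_4$ and bounded in $C^1$ uniformly in $k$, such that*
$$\|u\|_W\le C\|(D+V)u\|_{W'},\qquad \|u\|_2\le C\|(D+V)u\|_2 .$$
*The constant $C$ depends on $L_0$ but not on $k$.*

**Proof.** The components of $\hat L$ are copies of those of $L_0$, and their operators form a precompact family. The conclusion of Proposition 6.1 is an open condition, so finitely many potentials suffice. Lemma 5.2 gives the first inequality. Since $W\le CW'$, applying it to eigenfunctions gives the second. ∎

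## 7. Exact Solutions.

We now fix $L_0$ and $h$, and allow all constants to depend on them. Take $L$ and $V$ from Corollary 6.2 with $k$ large, and put $N=N_k$ and $t=\epsilon_k^{2/3}$.

The letter $B$ denotes various powers of $\log\frac1t$. Two parameters $R$ and $1/\eta$ will be chosen later as much larger powers. It matters that *$B$ never depends on $R$ or $\eta$*, although the symbol $\lesssim$ may.

Let $\Omega=B_{0.9}\cup(L-B_3)$. Let $\omega$ be a cutoff supported in $\Omega$ and equal to 1 on $B_{0.8}\cup(L-B_4)$. The working region is $B_{1/2}$. Integral norms use the measure $dv/N$, and $H^{\pm1}$ refers to derivatives along $\Omega$.

By Proposition 2.4(c) and Theorem 5.4(3), this measure on $\Omega$ has density at most $B$ in $X$ at all scales above $\epsilon_k$.

### The nonlocal term.

A field $u$ on $L$ is transported to $Z$. Let $\tilde u(x,\xi)$ be its expectation over a random disc through $(x,\xi)$. Let $\tilde u^\eta$ be the smoothing of $\tilde u$ at scale $\eta$ by a heat kernel on $G(\phi)$.

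**Lemma 7.1.** *For large $M$, the norm of $\tilde u-\tilde u^\eta$ in $L^2_xH^{-M}_\xi$ is at most $C\eta^{1/3}\|u\|_{H^1(B_{0.6})}$.*

**Proof.** Expanding in $\xi$, it suffices to treat the average $Au(x)$ of $\tilde u$ against one smooth function of $\xi$. Let $\mathcal S$ be smoothing along the discs at scale $s$. Then $\|u-\mathcal Su\|_2\le Cs\|u\|_{H^1}$.

The kernel of $A\mathcal S(A\mathcal S)^*$ on $X$ is supported at distances $r\le Cs$. In polar coordinates one sees that it is at most $Cs^{-3}r^{-4}$, and that its gradient is at most $Cs^{-3}r^{-5}$. Hence $\|(1-H_\eta)A\mathcal S\|^2\le C\eta/s$. Take $s=\eta^{1/3}$. ∎

At a point of $\Omega$ with tangent plane $\xi_0$ define
$$\mathcal Au=4\,\mathbf E\big[\,n\,\langle n,\tilde u^\eta(x,\xi_1)\rangle\,\big],$$
where $\xi_1$ is drawn from the transition probability and $n=n(\xi_0,\xi_1)$. Note that $4\,\mathbf E[n\otimes n]$ is the identity on $\xi_0^\perp$. Put
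$$\mathcal M_\tau=D+(1-\mathcal A)^*(V+\tau\omega^2)(1-\mathcal A).$$

**Proposition 7.2.** *If $\eta\le1/B$ for a suitable $B$, there is $\tau\in[0,1/B]$ such that $\|\mathcal M_\tau^{-1}\|_2\le B$.*

**Proof.** We first claim that
$$\|u\|_{L^2(B_{0.8})}\le C\big(\|Du\|_{L^2(B_{0.8})}+\|(1-\mathcal A)u\|_{L^2(B_{0.8})}\big).\tag{7.1}$$
By Lemma 7.1 and interior estimates, it suffices to prove this on the fixed family $Z$, with $\eta=0$.

Suppose the right side tends to zero along a sequence of norm one. By Lemma 7.1 the fields $\mathcal Au$ are precompact. So a subsequence converges to some $u\ne0$ with $u=\mathcal Au$ and $Du=0$.

Pairing the first equation with $u$ gives $\mathbf E\langle n,u(\xi_0)-u(\xi_1)\rangle^2=0$. By Lemma 3.1, $u$ is the normal component of a vector field $v$. For every smooth $S\perp\psi$ we then have
$$(\partial_\psi S)(v)=\int\langle Du_S,u\rangle\,dz=0 .$$
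Lemma 2.1 gives $v=0$, a contradiction. This proves (7.1).

The field $\mathcal Au$ depends only on the restriction of $u$ to $B_{1/2}$. So (7.1) and Corollary 6.2 give
$$\|u\|_2\le B\big(\|\mathcal M_\tau u\|_2+\|\omega(1-\mathcal A)u\|_2\big).$$
The eigenvalues of $\mathcal M_\tau$ increase with $\tau$ at the rate $\|\omega(1-\mathcal A)u\|_2^2\le B$. By the last inequality, this rate is at least $1/B$ for eigenvalues within $1/B$ of zero.

By Lemma 7.1, $\mathcal M_0-(D+V)$ is the sum of an operator of rank at most $B$ and an operator which is small from $H^1$ to $H^{-1}$. So $\mathcal M_0$ has at most $B$ eigenvalues in a fixed interval about zero. Only these can reach zero for $\tau\le1/B$.

Hence the set of such $\tau$ for which there is an eigenvalue in $[-s,s]$ has measure at most $Bs$. Taking $s$ to be a small enough negative power of $\log\frac1t$ proves the proposition. ∎

Rename $V+\tau\omega^2$ as $V$. The estimates of Corollary 6.2 persist. Put
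$$\Gamma=(D+V)^{-1},\qquad \mathcal M_\tau=D+V+\mathcal K .$$
By interior estimates the kernel $\Gamma(x,y)/W(x)$ is tame for $y\in\Omega$.

### The last generation.

Take $K=(Rt)^{-2}$ and $\ell=K^{-2/5}$. We now allow principal feet anywhere in $\Omega$, with intensity
$$I_0=C\omega^2+8\,\mathrm{sign}(\mu)\,\langle Vn_1,n_2\rangle\ \ge0 .$$

*The other feet have density at most $B$ in $Z$*, even if $\varpi$ is replaced by $\varpi/|\mu|$. To see this, choose $j$ with $t^{1/2}\le\epsilon_j\le t^{1/4}$, and group the points outside $B_3$ by their ancestor in $L_j$. Within a group the tangent planes agree up to $C\epsilon_j$. So the laws of the offsets $t(o_i-o_0)$, which are smooth at a scale $\gtrsim t$, agree up to $O(\epsilon_j)$. A common random offset does not increase the density bound in Theorem 5.4(3). Now sum over the groups.

The mean force of $I_0$ at the principal feet is zero, by invariance and oddness. The forces of each joint sum to zero, so $|H_\lambda\pi_*f_{I_0}|\lesssim t/\lambda=\lambda$. Thus (4.3) holds with $S=\mathcal R(1-H_\lambda)\pi_*f_{I_0}$. The Balancing Lemma gives an even intensity $0\le I_1\le B$ such that $f_{I_0+I_1}$ is negligible.

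Sample joints with intensity $I_0+I_1$. Since $\mathrm{vol}\,L\le t^{-C}$, the Poisson process in the proof of Lemma 4.3 succeeds with probability tending to one. Let $L'$ be the result of inserting the joints.

Let $\mathcal Q$ be the operator sending $w$ to the point sources $-t^2q_ew$, where $w$ is evaluated at the feet of the joint $e$. Let $\Pi$ be the operation of averaging over cubes of side $t^{1/10}$ in $\Omega$.

**Lemma 7.3.** *For suitable $R$ and $\eta$, with probability tending to one, every field $w$ on $\Omega$ satisfies*
$$\|w\|_\infty\le t^{-1/500}\,\|w+\Gamma(\Pi\mathcal Q\Pi-V)w\|_\infty .$$

**Proof.** Put $\mathcal E=\Pi\mathcal Q\Pi-V-\mathcal K$. The density bound and Chernoff's inequality give $\|\mathcal E\|_\infty\le B$. We claim that
$$\|\mathcal E\|_{H^1\to H^{-1}}\le BR^{-1/2}+BR^C\eta^{1/3}.\tag{7.2}$$

Each joint contributes to $\Pi\mathcal Q\Pi$ a matrix of norm $\lesssim t^{1.7}$. By the matrix Bernstein inequality [Tr], their sum is within $O(t^{0.85})$ of its mean in the $L^2$ operator norm. The deleted joints contribute $O(K\ell^3)$. Removing $\Pi$ from the mean costs $O(t^{1/10})$ on $H^1$.

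By (3.1), up to an error $BR^{-1/2}\|w\|_2^2$, the mean quadratic form is the integral of
$$\int2\,\mathrm{sign}(\mu)\,(I_0+I_1)\,l_1l_2\,\beta(R^{1/2}\mu)\,d\varpi^0$$
over the principal foot. The product $l_1l_2$ is affine in the value at each of the other two feet. So these values may be replaced by $\tilde w$.

The positions and planes of those feet have a smooth joint density, with bounds $R^C$. By Lemma 7.1 we may replace $\tilde w$ by $\tilde w^\eta$ at a cost $BR^C\eta^{1/3}\|w\|_{H^1}^2$. We may then set the offsets to zero and drop the cutoff $\beta$.

The even intensities now contribute nothing. The odd one contributes
$$16\,\mathbf E\big[\langle Vn_1,n_2\rangle\,l_1l_2\big]=\big\langle V(1-\mathcal A)w,(1-\mathcal A)w\big\rangle .$$
This proves (7.2).

Fix $p>3$ with $N^{1/p}\le t^{-1/1000}$, which is possible by Theorem 5.4(5). Choose $R$ to be a large power of $B$, depending on $p$, and then $1/\eta$ a large power of $R$. By (7.2) and Proposition 7.2, the operator $1+\Gamma(\mathcal K+\mathcal E)$ has an inverse of norm at most $B$ on $L^2$.

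Interpolating between $L^2$ and $L^\infty$ gives $\|(\Gamma\mathcal E)^2\|_p\le BR^{-1/p}\le\frac12$. So $1+\Gamma\mathcal E$ has an inverse of norm at most $B$ on $L^p$. Also $\|\mathcal Kw\|_\infty\lesssim\|w\|_2$, because $\mathcal A$ contains a smoothing at scale $\eta$.

Therefore the inverse of $1+\Gamma(\mathcal K+\mathcal E)$ on $L^p$ has norm $\lesssim1$. Finally $\Gamma$ maps $L^p$ to $L^\infty$ with norm at most $CN^{1/p}$. ∎

### The linearization on $L'$.

Now let $\rho$ refer to the feet of all joints, old and new, while $W$ keeps its meaning from §5. Put $r=t^{9/10}$. Let $\beta$ equal 1 within distance $r$ of the new feet and vanish beyond $2r$. For fields on $L'$ define
$$\|u\|=\sup W^{-1}\|u\|_{C^{3/2}_\rho},$$
$$[g]=\|\Gamma((1-\beta)g)\|_W+t^{-2}\max_e\int_{\rho\le2r}|g|+\sup W^{-1}\|\rho g\|_{C^{1/2}_\rho}.$$
The integral is taken near a single new joint $e$.

**Proposition 7.4.** *The linearization $D'$ on $L'$ satisfies $\|u\|\le t^{-1/100}[D'u]$.*

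**Proof.** Let $g=D'u$ and $\delta=t^{1/10}\|u\|+[g]$. Regard $u^\circ=(1-\beta)u$ as a field on $L$. Then
$$Du^\circ=(1-\beta)g+\sum k_i ,$$
with one source $k_i$ for each new foot $x_i$. It is supported in $r\le\rho\le2\ell$, and
$$|k_i|\lesssim\big(r^{-1}1_{\rho\le2r}+t^3\rho^{-4}\big)\|u\|.$$
Define
$$f_i=\int k_i,\qquad v_i=-\int\Gamma_0(x_i-y)\,k_i(y)\,dy .$$

Apply Green's formula on one joint to $u$ and $\beta J$, where $J$ is a rescaled field $J_{v'}$ from Proposition 3.2(3). On $L'$ we have $|D'J|\lesssim1$, and on the ends $J=v_i'+t^2\Gamma_0(qv')_i+O(t^3\rho^{-3})$. Since $v'$ is arbitrary and $q$ is symmetric, we obtain
$$|f-t^2qv|\lesssim(t^3/r+r^3)\|u\|+\int_{\rho\le2r}|g|\ \lesssim\ t^2\delta .\tag{7.3}$$

Put $w=\Gamma\big(Vu^\circ+\Pi\sum f_i\,\delta_{x_i}\big)$, where $\delta_{x_i}$ is the Dirac measure. We compare $w$ with $u^\circ$, using the count of feet in Lemma 4.3.

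The first moment of $k_i$ is $\lesssim r^3\|u\|$. So replacing all sources at distance at least $\ell/10$ by point sources changes the potential by
$$\lesssim r^3(\ell^{-3}+K)\|u\|\lesssim\delta .$$
Applying $\Pi$ to these point sources changes it by $\lesssim(t^2\ell^{-2}+t^{1/10})\|u\|+[g]\lesssim\delta$. Hence
$$u^\circ=w+O(\delta W)\quad\text{at distance}\ \ge\ell/10\ \text{from the new feet}.\tag{7.4}$$

At a foot $u^\circ(x_i)=0$, and the potential of $k_i$ itself is $-v_i+O(\delta)$. So the same comparison gives $v_i=\Pi w(x_i)+O(\delta)$. The balls excluded in (7.4) contribute $O(\delta)$ to $\Gamma V(u^\circ-w)$. With (7.3) we conclude that
$$w+\Gamma(\Pi\mathcal Q\Pi-V)w=O(\delta W).$$

Lemma 7.3 bounds $w$ on $\Omega$, and this equation then gives $\|w\|_W\lesssim t^{-1/500}\delta$. By (7.4) the same bound holds for $u$ away from the new feet. Inequality (3.3) with $\gamma=1/1000$ extends it over the new joints, with a loss of at most $t^{-1/1000}$.

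Schauder estimates now give $\|u\|\lesssim t^{-3/1000}\big(t^{1/10}\|u\|+[g]\big)$, and the proposition follows. ∎

**Proof of Theorem 1.1.** The operator $D'$ is symmetric and injective, so it is invertible.

The error $\chi'$ of $L'$ is given by (4.5). The old error is $\lesssim t^{3/2}$, and the mean force is negligible. So (4.6) gives
$$[\chi']\lesssim t^{7/5}.$$

By (2.1) the nonlinear term is pointwise $\lesssim\|u\|^2W^2\rho^{-2}$. Near the old joints, $W^2\rho^{-2}\le C\epsilon_k^{-4/5}W'=Ct^{-6/5}W'$. Near the new ones, $\rho^{-2}$ is at most $t^{-4/3}$ plus one term for each foot, supported within distance $t^{2/3}$ and of integral $O(t^{2/3})$. Using the count of feet again, we find
$$[Q(u)-Q(u')]\lesssim t^{-4/3}\big(\|u\|+\|u'\|\big)\|u-u'\|.$$

For large $k$, the map $u\mapsto-D'^{-1}(\chi'+Q(u))$ is therefore a contraction of the ball $\|u\|\le t^{1.38}$. Its fixed point satisfies $E(u)=0$ and is smooth by elliptic regularity. The graph of $u$ is a closed immersed associative submanifold $A$.

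We obtained $A$ from copies of the immersion in Proposition 2.4 by small displacements and by surgeries in small balls. So $[A]=n'[T]$ for a positive integer $n'$.

In the rescaled metric the chains swept out have total mass at most $C\,\mathrm{vol}\,A$, with $C$ independent of $h$. In the original metric, $A/n'$ is therefore within flat distance $\epsilon_0^2+Ch$ of $T$. Letting $\epsilon_0\to0$ completes the proof. ∎

## 8. The Hodge Questions.

Since $b_1(X)=0$, harmonic 3-currents have no component in $\Lambda_7$ [J$_1$]. Thus every homology class has a harmonic representative of type $\Lambda(\phi)$.

The current $T_\psi(\alpha)=\int\alpha\wedge\psi$ is strictly $\phi$-positive, because its 3-vector is a positive multiple of the barycenter of $G(\phi)$. So the classes with strictly positive harmonic representative form a nonempty open cone $\mathcal P\subset H_3(X,\mathbf R)$.

**Proof of Corollary 1.2.** The rational points of $\mathcal P$ span $H_3(X,\mathbf Q)$, and Theorem 1.1 applies to each of them. The limit $T$ has support equal to $X$, so the union of the $A_j$ is dense. Finitely many closed immersed 3-manifolds cannot be dense in $X$. ∎

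**Proof of Corollary 1.3.** A closed immersed associative submanifold is a $\phi$-cycle, so Theorem 1.1 answers Hodge Question II. If $\psi$ has integral periods, the case $T=T_\psi$ answers the question for the class of $\psi$.

For Hodge Question I, let $c$ be any integral class. Choose an integral class $c'\in\mathcal P$ so large that $c+c'\in\mathcal P$. A positive multiple of $c$ is then the difference of two $\phi$-cycles, and this difference is a $\Lambda(\phi)$-cycle. ∎

**Remark 8.1.** By [HL$_2$, Prop. 6.13], every integral class $c\in\mathcal P$ satisfies $\|kc\|_{\mathbf Z}=k\|c\|_{\mathbf R}$ for some $k>0$. In that multiple, every mass-minimizing integral cycle is associative.

**Remark 8.2.** Apply Theorem 1.1 to rational classes tending to $[T_\psi]$. This gives closed associatives whose normalized volume measures converge to the normalized riemannian measure of $X$.
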